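\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem*{remark*}{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\ve{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{Minors of the derivative and least energy of homotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the least $p$-energy in homotopy classes of maps from a closed manifold into a closed simply connected manifold $N$. We prove that up to a multiplicative and an additive constant it equals the least $L^{p/2}$ energy of the $2\times2$ minors of the derivative. In other words, area controls length up to homotopy. This holds for all $1\leq p<\infty$, including the conformally invariant exponent, with no logarithmic loss. The same is true for $k\times k$ minors and all domains if and only if $\pi_j(N)$ is finite for $j<k$.

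Both results follow from a description of the least energy in terms of the real homotopy type of $N$. We represent maps by flat connections with coefficients in the minimal model, and fix the gauge at a variable scale. At integer exponents a second gauge transformation makes the connection vanish on the necks between bubbles.
\end{abstract}

\section*{Introduction}

Homotopy invariants of maps are often integrals of expressions in pulled back differential forms. If the target is simply connected only forms of degree at least two are needed, and their pullbacks depend on the derivative through its $2\times2$ minors. This is why the quartic terms of the Skyrme and Faddeev models detect topology. Gromov \cite{Gr} turned the observation into a program of estimating homotopy by the dilation of areas, and bounded rational homotopy invariants in this way. Guth \cite{Gu} continued it for minors of higher order.

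A basic quantitative question in this program is how much is lost by looking at areas only. For an individual map the loss is unlimited, since a map with small minors may stretch one direction arbitrarily. We ask whether such stretching can always be undone by a homotopy. Our answer is that every smooth map $f:M\to N$ of closed manifolds with $N$ simply connected is homotopic to a smooth map $g$ with
\begin{equation}\label{intro}
\int_M|dg|^p\leq C\Big(1+\int_M|{\wedge^2}df|^{p/2}\Big),\qquad C=C(M,N,p).
\end{equation}
We also determine the simply connected targets for which $2$ can be replaced by a given $k$.

Inequality \eqref{intro} was known in cases where both infima can be estimated separately. The model is Rivi\`ere's theorem \cite{Ri} that the least $3$-energy of maps $S^3\to S^2$ grows as the power $3/4$ of the Hopf invariant. Its lower bound comes from an integral formula that only involves minors, and its upper bound from an explicit construction. Hardt and Rivi\`ere \cite{HR} extended such lower bounds to all rational homotopy groups. However, for general targets the growth is not known, and in the Lipschitz setting the powers predicted by integral formulas need not be attained \cite{BM,BGM}. Comparisons between the conformal energy and the Jacobian integral of a homotopy class appear in \cite{DV}. We know of no earlier result of the form \eqref{intro} for general targets and finite $p$.

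The closest earlier work is Manin's {\it shadowing principle} \cite{Mn}. It turns uniformly bounded forms representing a homotopy class into a Lipschitz map, and immediately gives the analog of \eqref{intro} for $p=\infty$. We use it as a black box. Our contribution is a version for finite $p$, where one has to deal with forms that concentrate on arbitrarily many scales.

We treat this as a problem of gauge theory. Following Sullivan \cite{Su}, the forms pulled back by a map make up a generalized flat connection, and homotopies act on it as gauge transformations. Flat connections represent maps in a similar way in the Skyrme model \cite{AK}. In the spirit of Uhlenbeck's theorem \cite{Uh} we find a gauge in which the connection is bounded on every ball where its scale invariant energy is bounded. This is enough unless $p$ is an integer not exceeding $\dim M$. In that case bubbles of energy are separated by long necks. The shadowing principle charges a constant for each scale in a neck, and the energy does not bound the number of scales. We show that the connection can be gauged to zero on the necks, which can then be shortened.

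The paper is organized as follows. Section~\ref{S1} introduces the functionals. In Section~\ref{S2} we represent maps by flat connections and recall the shadowing principle. Section~\ref{S3} reduces the problem to a skeleton of $M$, defines the scale at which energy concentrates and locates the necks. In Section~\ref{S4} we remove the connection from a neck, and in Section~\ref{S5} we construct the bounded gauge. The main theorems are stated and proved in Section~\ref{S6}. We end with some open problems.

\section{Energy functionals}\label{S1}

In this section we define the functionals to be compared and point out an obstruction to the comparison.

Let $M$ and $N$ be closed connected Riemannian manifolds, with $n:=\dim M$ and $N$ simply connected. For a smooth map $f:M\to N$ let $\lambda_1\geq\lambda_2\geq\dots$ be the singular values of $df$, completed by zeros. Set $|{\wedge^k}df|:=\lambda_1\cdots\lambda_k$, then
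\begin{equation}\label{mono}
|{\wedge^j}df|^{1/j}\leq|{\wedge^k}df|^{1/k}\quad\text{for }j\geq k.
\end{equation}
\begin{definition}[Least energies]
For $1\leq p<\infty$ and $k\geq1$ set
$$
E_{k,p}(f):=\int_M|{\wedge^k}df|^{p/k},\qquad
e_{k,p}[f]:=\inf\{E_{k,p}(g)\mid g\text{ is smooth and homotopic to }f\}.
$$
\end{definition}
Thus, $E_{1,p}$ is the usual $p$-energy, $E_{2,4}$ is the Skyrme term up to a choice of norm, and all $E_{k,n}$ are conformally invariant. Allowing Lipschitz $g$ does not change the infima, because mollification followed by projection to $N$ makes derivatives converge boundedly almost everywhere. By \eqref{mono} we have $e_{k,p}\leq e_{1,p}$. The reverse inequality can fail badly.

\begin{example}\label{E:fail}
Let $j$ be the least index with $\pi_j(N)$ infinite and suppose that $j<k$. By the rational Hurewicz theorem there are a closed $j$-form $\omega$ on $N$ and maps $\alpha_q:S^j\to N$ with $\int\alpha_q^*\omega=q$ for all integers $q$. Take $M=S^j\times S^{n-j}$ with $n>j$, and let $f_q$ be $\alpha_q$ composed with the projection. Then $E_{k,p}(f_q)=0$. On the other hand, integration over the spheres $S^j\times\{y\}$ gives $e_{1,p}[f_q]\geq c|q|^{p/j}$ for $p\geq j$.
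\end{example}

We will see that this is the only obstruction. From now on $p$ is fixed and
$$
m:=\min(n,\lfloor p\rfloor).
$$
Positive constants denoted $c,C$ may change from line to line. They depend only on $M,N,p$ and on auxiliary choices made once for these data, never on maps or connections.

\section{Maps as flat connections}\label{S2}

This section recalls what we need from real homotopy theory \cite{Su,FHT} and restates our problem in its terms.

Fix a {\it minimal model} $\mu:(\Lambda V,d)\to\Omega(N)$. Here $\Lambda V$ is the free graded commutative algebra on $V=\bigoplus_{j\geq2}V^j$, where
\begin{equation}\label{Vj}
V^j\simeq\Hom(\pi_j(N),\R)
\end{equation}
is finite-dimensional, and $\mu$ is a homomorphism of differential graded algebras inducing an isomorphism in cohomology. Fix a basis in each $V^j$ and call its elements {\it generators}. If $v$ is a generator of degree $j$ then $dv$ is a polynomial in generators of degrees between $2$ and $j-1$.

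\begin{definition}[Connections]
A connection on a manifold $W$ is a homomorphism of differential graded algebras $a:\Lambda V\to\Omega(W)$. Its density is
$$
|a|:=\sum_{\deg v\leq m}|a(v)|^{1/\deg v},
$$
with the sum over generators. A homotopy is a connection on $W\times[0,1]$. Its restrictions $a,b$ to the two ends are called gauge equivalent, $a\sim b$.
\end{definition}
All our connections are flat, the flatness equation being $da(v)=a(dv)$. The connection vanishing on all generators is denoted $0$. The same definitions apply to piecewise smooth forms on polyhedra. A map $f$ is represented by the connection $f^*\mu$, and pullbacks of a connection by smoothly homotopic maps are gauge equivalent.

Gauge equivalence is an equivalence relation, and it does not change if homotopies are required to be polynomial in $t\in[0,1]$. In the latter form it makes sense for homomorphisms from $\Lambda V$ to any commutative differential graded algebra. The {\it lifting lemma} says that a homomorphism of such algebras that is an isomorphism in cohomology induces a bijection on equivalence classes, see \cite[\S12]{FHT}.

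\begin{definition}[Least energy of a gauge class]
$$
e^\mu_p[f]:=\inf\Big\{\int_M|a|^p\ \Big|\ a\sim f^*\mu\Big\}.
$$
\end{definition}
Our goal is to bound $e_{1,p}$ by $e^\mu_p$. Gauge transformations will be built one generator at a time by the following standard formula. For a form $\xi=\alpha(t)+dt\wedge\beta(t)$ on $W\times[0,1]$ set $I\xi:=\int_0^t\beta(\tau)\,d\tau$. Then
\begin{equation}\label{Iformula}
dI\xi+Id\xi=\xi-\alpha(0).
\end{equation}

\begin{lemma}\label{L:extend}
Let $a$ be a connection on $W$, and let $H$ be a homotopy from $a$ to some $b$ defined on the generators of degree less than $j$. For a generator $v$ of degree $j$ set
$$
\gamma_v:=a(v)+\big(IH(dv)\big)\big|_{t=1}.
$$
Then $d\gamma_v=b(dv)$. For any $(j-1)$-form $\eta_v$ on $W$ the formulas
\begin{equation}\label{ext}
H(v):=a(v)+IH(dv)+d(t\eta_v),\qquad b(v):=\gamma_v+d\eta_v
\end{equation}
extend the homotopy to $v$.
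\end{lemma}
\begin{proof}
The form $H(dv)$ is closed, so $dIH(dv)=H(dv)-a(dv)$ by \eqref{Iformula}. Hence $dH(v)=H(dv)$. The rest follows by restricting to $t=0$ and $t=1$.
\end{proof}

Homotopies built in this way are polynomial in $t$, of degree bounded in terms of $j$. By {\it coefficients} of $H(v)$ we mean the forms on $W$ that multiply $t^i$ and $t^idt$. Note that $\gamma_v-a(v)$ and the coefficients of $IH(dv)$ are fixed linear combinations of products of coefficients for the earlier generators. Each product has degree $j$ and each factor has positive degree.

To get from connections back to maps we use the following result.
\begin{theorem*}[Shadowing principle, {\cite[Theorem 4.1]{Mn}}]
Let $X$ be a finite $m$-dimensional simplicial complex in which every simplex is regular with unit edges. Let $F:X\to N$ be piecewise smooth and let $b\sim F^*\mu$ be a connection on $X$ with $|b|\leq A$. Then $F$ is homotopic to a $C(A+1)$-Lipschitz map. The constant depends on $N$, its model and $m$, but not otherwise on $X$.
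\end{theorem*}
We will apply it to a triangulation of variable mesh $\rho$ on an $m$-skeleton of $M$. The task is therefore to achieve $|b|\leq C/\rho$ with $\int\rho^{-p}$ bounded linearly by the energy of the original connection.

\section{Concentration scale}\label{S3}

In this section we move the problem to a neighborhood of a cubical complex in a Euclidean space. We then introduce a first candidate for $\rho$ and find where it is too small.

Fix a smooth triangulation of $M$ with vertices $1,\dots,D$. Let $K$ be the set of $x\in[0,1]^D$ such that $\max x_i=1$ and $\{i\mid x_i>0\}$ spans a simplex. It is a union of $n$-dimensional faces of the unit cube. The map $x\mapsto x/\sum x_i$ gives a bi-Lipschitz homeomorphism $h:K\to M$ that is smooth on each closed face. Let $L$ be the $m$-skeleton of $K$. Integrals over $L$ and its subsets are taken with respect to the $m$-dimensional measure.

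\begin{lemma}\label{L:shadow}
Let $\rho:L\to(0,A]$ be continuous and $A$-Lipschitz on each cube. Let a map $F:L\to N$ and a connection $b\sim F^*\mu$ be smooth on each cube, with $|b|\leq A/\rho$. Then $F$ is homotopic to a Lipschitz map $g$ with $|dg|\leq C(A)/\rho$.
\end{lemma}
\begin{proof}
Subdivide the cubes of $L$ dyadically, stopping as soon as the side of a cube is at most $\ve$ times the minimum of $\rho$ on it, where $\ve=\ve(A)$ is small. On each final cube $\rho$ is comparable to its side, so touching cubes have comparable sides. Subdivide the faces by the common refinement of the subdivisions induced from the adjacent cubes. Then triangulate in the order of increasing dimension by coning from the centers.

This is the usual Whitney triangulation. Its simplices have finitely many shapes, from a list depending only on $A$ and $m$, and their sizes are comparable to $\rho$. The metric that makes them regular with unit edges is therefore $C(A)$-equivalent to $|dx|/\rho$. In this metric $|b|\leq C(A)$ and the shadowing principle applies.
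\end{proof}

For an $m$-cube $\sigma$ of $L$ let $P_\sigma$ be its affine span and $U_\sigma\subset\R^D$ its open $\frac14$-neighborhood in the maximum norm. Set $U:=\bigcup U_\sigma$. The coordinates that vary on $\sigma$ will be called {\it tangential}. The next lemma combines two familiar devices, generic skeleta \cite{Wh,HL} and opening of maps \cite{BL}.

\begin{lemma}\label{L:open}
For every connection $a$ on $M$ there is a smooth map $\psi:U\to M$ such that

\noindent{\rm(i)} $\psi|_L$ is homotopic to $h|_L$ and $|d\psi|\leq C$;

\noindent{\rm(ii)} $u:=|a|\circ\psi$ satisfies $\int_Uu^p\leq C\int_M|a|^p$;

\noindent{\rm(iii)} $\partial\psi/\partial x_i=0$ wherever $x_i\notin[\frac13,\frac23]$. In particular, on $U_\sigma$ the map $\psi$ depends only on the tangential coordinates.
\end{lemma}
\begin{proof}
Let $\theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. The map $\pi(x):=(\theta(x_1),\dots,\theta(x_D))$ sends $U_\sigma$ to $\sigma$. Hence $h\circ\pi$ is smooth on $U$, and $\pi|_L$ is homotopic to the identity along straight segments.

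Embed $M$ into a Euclidean space and let $\Pi$ be the nearest point projection to $M$. For $w$ in a small fixed ball set $\psi_w(x):=\Pi(h(\pi(x))+w)$. All these maps satisfy (i) and (iii). Since $\Pi$ is a submersion, for every $x$ the average of $|a|^p(\psi_w(x))$ over $w$ is at most $C\int_M|a|^p$. By Fubini's theorem (ii) holds for some $w$.
\end{proof}

Extend $u$ by zero to $\R^D$. Denote by $\av_B$ the average over a Euclidean ball $B\subset\R^D$ and set $s_0:=1/(100m)$.
\begin{definition}[Concentration scale]
$$
r(x):=\sup\big\{s\leq s_0\ \big|\ t^p\av_{B(y,t)}u^p\leq1\text{ for all }B(y,t)\subset B(x,s)\big\}.
$$
\end{definition}
The function $r$ is $1$-Lipschitz. It has a positive lower bound because $u$ is bounded, although we have no control over that bound.

\begin{lemma}\label{L:scale}
{\rm(i)} If $p>m$ then $\int_Lr^{-p}\leq C\big(1+\int_Uu^p\big)$.

\noindent{\rm(ii)} If $p=m$ then there is a family of at most $C\int_Uu^m$ disjoint annuli
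$$
A=\{x\in\sigma\mid\delta<|x-z|<R\}
$$
with the following properties. On the closure of each of them the tangential coordinates lie in $(\frac14,\frac34)$, and
\begin{equation}\label{neck}
\int_Au^m\leq1,\qquad\tfrac1{20}|x-z|\leq r(x)\leq2|x-z|\quad\text{on }A.
\end{equation}
The integral of $r^{-m}$ over the rest of $L$ is at most $C\big(1+\int_Uu^m\big)$.
\end{lemma}
\begin{proof}
Fix $\sigma$ and let $\nu$ be the integral of $u^p$ over $P_\sigma\cap U_\sigma$. By Lemma~\ref{L:open}(iii) we have $\nu\leq C\int_Uu^p$. Call a ball $B(z,s)$ {\it heavy} if
$$
z\in P_\sigma,\qquad\dist(z,\sigma)\leq s_0,\qquad s\leq s_0,\qquad s^p\av_{B(z,s)}u^p>1.
$$
For such a ball $r(z)\leq s$, and the integral of $u^p$ over $B(z,s)\cap P_\sigma$ is at least $cs^{m-p}$.

Choose disjoint heavy balls $B(z_i,s_i)$ successively, each with radius at most twice the infimum of the radii still available. The radii are bounded below, so the process stops. Every heavy ball of radius $s$ meets a chosen one with $s_i\leq2s$, and
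\begin{equation}\label{sum}
\sum_is_i^{m-p}\leq C\nu.
\end{equation}
Let $x\in\sigma$ and $r(x)<s_0$. Then $B(x,\min(2r(x),s_0))$ contains a ball violating the inequality in the definition of $r$. Projecting its center to $P_\sigma$ we get a heavy ball $B(z,s)$ with $|z-x|+s\leq2r(x)$. Therefore,
\begin{equation}\label{rlower}
r(x)\geq\min\Big(s_0,\ \tfrac1{10}\min_i\big(s_i+|x-z_i|\big)\Big)\quad\text{on }\sigma.
\end{equation}
If there are no heavy balls then $r=s_0$ on $\sigma$ and there is nothing to prove.

(i) For $p>m$ the integral of $(s_i+|x-z_i|)^{-p}$ over $P_\sigma$ equals $Cs_i^{m-p}$. Now use \eqref{sum} and \eqref{rlower}.

(ii) Let $S\subset P_\sigma$ consist of the centers $z_i$ and of one more point at distance $s_i/2$ from each $z_i$. By \eqref{sum} it has at most $C\nu$ points. Let $\lambda(x)$ be the distance from $x$ to the second nearest point of $S$, known as the local feature size \cite{Ru}. Then $\lambda(x)\leq s_i+|x-z_i|$ for all $i$, so $r\geq\min(s_0,\lambda/10)$ on $\sigma$.

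\smallskip\noindent{\bf Clusters.} For $Z\subset S$ with at least two points set
$$
\delta_Z:=\diam Z,\qquad R_Z:=\min\big(s_0,\dist(Z,S\setminus Z)\big).
$$
Call $Z$ a {\it cluster} if $R_Z\geq100\delta_Z$. Two clusters are nested or disjoint, since otherwise $\delta_Z\geq100\delta_{Z'}$ and $\delta_{Z'}\geq100\delta_Z$. Hence there are at most $|S|$ of them. Pick $z_Z\in Z$ and set
$$
A_Z:=\{x\in P_\sigma\mid4\delta_Z<|x-z_Z|<R_Z/4\}.
$$
These annuli are disjoint. Indeed, if $Z\subsetneq Z'$ then $R_Z\leq\delta_{Z'}$ and $A_Z$ lies in the hole of $A_{Z'}$. If $Z\cap Z'=\emptyset$ then $|z_Z-z_{Z'}|\geq\max(R_Z,R_{Z'})$. On $A_Z$ we have
\begin{equation}\label{lam}
\lambda(x)\geq|x-z_Z|-\delta_Z.
\end{equation}

Let $B(z_i,s_i)$ be the chosen ball containing $z_Z$. All other points of $S$ are at least $s_i/2$ away from $z_Z$, so $s_i\leq2\delta_Z$ and $|z_i-z_Z|\leq\delta_Z$. We claim that the tangential coordinates of $z_i$ lie in $[0.3,0.7]$. If one of them does not, move $z_i$ by $R_Z/8$ along that coordinate toward $\frac12$, and call the result $x$. By Lemma~\ref{L:open}(iii) the ball $B(x,s_i)$ is heavy. It meets a chosen ball of radius at most $2s_i$, so $\lambda(x)\leq5s_i\leq10\delta_Z$. But $x\in A_Z$, and \eqref{lam} gives $\lambda(x)\geq R_Z/8-2\delta_Z>10\delta_Z$, a contradiction.

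Thus, the tangential coordinates lie in $(\frac14,\frac34)$ on the closure of $A_Z$. The lower bound on $r$ in \eqref{neck} follows from \eqref{lam}. The upper one follows from $r(x)\leq s_i+|x-z_i|\leq3\delta_Z+|x-z_Z|$. Finally, cut each $A_Z$ by concentric spheres into annuli with $\int u^m\leq1$. This produces at most $|S|+\nu$ annuli, which form our family.

\smallskip\noindent{\bf The complement.} Let $x\in\sigma$ lie in no $A_Z$ and set $s:=\lambda(x)$. The points with $s\geq s_0/20$ contribute at most $C$ to $\int r^{-m}$, so assume $s<s_0/20$. Let $Z$ be the set of points of $S$ within $20s$ of $x$. If $\delta_Z<s/20$ then all of them are at distances between $0.95s$ and $1.05s$ from $x$, and $R_Z\geq18s$. This makes $Z$ a cluster with $x\in A_Z$. Hence $\delta_Z\geq s/20$.

As in \cite{Go}, order $S=\{y_1,y_2,\dots\}$ so that each $y_l$ is farthest from the set of its predecessors. Let $d_l$ be this distance, with $d_1=\infty$. The $d_l$ do not increase, and every point of $S$ is within $s/50$ of some $y_l$ with $d_l>s/50$. Since $\delta_Z\geq s/20$, two different such $y_l$ lie within $21s$ of $x$. For the later of the two $s/50<d_l\leq42s$. Therefore,
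$$
|x-y_l|\leq1050\,d_l\quad\text{and}\quad\lambda(x)\geq d_l/42.
$$
For each $l\geq2$ the integral of $\lambda^{-m}$ over the points with these two properties is at most $C$. Summing over $l$ gives $C|S|\leq C\nu$.
\end{proof}

The annuli can not be ignored. By \eqref{neck} the integral of $r^{-m}$ over one of them is comparable to $\log(R/\delta)$, which can be arbitrarily large for a connection of given energy. Separating bubbles from necks is a standard step for critical Sobolev maps, see e.g. \cite{VS}. Here we have to carry it out for connections.

\section{Gauge theory on necks}\label{S4}

In this section $p=m\geq2$. We show that a connection with bounded energy on a long annulus can be made zero on all of it except near the ends. Note that the density scales as an inverse length, so $\int|a|^m$ is conformally invariant in dimension $m$.

\begin{definition}[Charges]
A charge on an oriented $\ell$-manifold is a connection $\omega$ that vanishes on all generators of degree other than $\ell$. Its periods are the numbers $\int\omega(v)$ with $\deg v=\ell$.
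\end{definition}
For $\ell\geq2$ any choice of $\ell$-forms $\omega(v)$ defines a charge. On a connected manifold two compactly supported charges with equal periods are gauge equivalent. Indeed, $\omega'(v)-\omega(v)=d\eta_v$ with $\eta_v$ compactly supported. One takes $H(v):=\omega(v)+d(t\eta_v)$ in degree $\ell$ and $H(v):=0$ in other degrees, and this homotopy is compactly supported.

\begin{lemma}\label{L:sphere}
Let $a$ be a connection on the round sphere $S^\ell$ with $\int|a|^m\leq A$.

\noindent{\rm(i)} If $\ell=m$ then $a$ is gauge equivalent to a charge with periods bounded by $C(A)$.

\noindent{\rm(ii)} If $\ell=m-1$ and $a\sim0$ then there is a homotopy $H$ from $a$ to $0$ of the form \eqref{ext} such that, for $\deg v\leq m$, every coefficient of $H(v)$ of degree $i$ has $L^{m/i}$ norm at most $C(A)$.
\end{lemma}
\begin{proof}
Say that an $i$-form is {\it controlled} if its $L^{m/i}$ norm is at most $C(A)$. Products of controlled forms are controlled by H\"older's inequality. If $\gamma$ is a controlled exact $j$-form with $2\leq j\leq m-1$ then its coexact primitive is controlled. This is the Sobolev inequality, which applies because $m/j>1$ and $\frac jm-\frac{j-1}m\leq\frac1\ell$.

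Apply Lemma~\ref{L:extend} successively in degrees $j<\ell$, keeping $b=0$. At each step $\gamma_v$ is controlled and closed, hence exact, and we take $-\eta_v$ to be its coexact primitive. Then $b(v)=0$ and the coefficients of $H(v)$ are controlled. In degree $\ell$ the forms $\gamma_v$ are again controlled. Taking $\eta_v=0$ from there on we get $a\sim\omega$, where $\omega$ is the charge with $\omega(v)=\gamma_v$. This proves (i).

In (ii) there is nothing to prove if $\ell=1$, since then $a=0$. For $\ell\geq2$ we claim that $\omega$ has zero periods. Both $\omega$ and $0$ take values in the subalgebra $\R\oplus\Omega^\ell(S^\ell)$, whose inclusion is an isomorphism in cohomology. By the lifting lemma they are equivalent in this subalgebra, and hence in its quotient $H^*(S^\ell;\R)$. A polynomial homotopy over the quotient vanishes on generators of degree less than $\ell$ for degree reasons. It therefore sends each generator of degree $\ell$ to a closed element $q(t)[\mathrm{vol}]$. So $q$ is constant and the claim follows.

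The forms $\gamma_v$ of degree $\ell=m-1$ are thus exact, and we can remove them by coexact primitives as well. In higher degrees we take $\eta_v=0$, which gives $H(v)=0$.
\end{proof}

\begin{lemma}\label{L:neck}
Let $a$ be a connection on the ball $\{|x|<R\}\subset\R^m$. Suppose that $R\geq16\delta$ and $\int|a|^m\leq A$ over the annulus $\{\delta<|x|<R\}$. Then a finite sequence of homotopies, stationary outside a compact subset of the annulus, transforms $a$ into a connection $a'$ with
$$
a'=0\ \text{ on }\{2\delta\leq|x|\leq R/4\},\qquad\int_{\delta<|x|<R}|a'|^m\leq C(A).
$$
\end{lemma}
\begin{proof}
{\bf Cutting a shell.} Consider one of the shells $\{\delta<|x|<2\delta\}$, $\{R/2<|x|<R\}$ and rescale it to $\{1<|x|<2\}$. We will make $a$ vanish near $|x|=\frac32$.

Let $\kappa$ be a smooth nondecreasing function with $\kappa(s)=s$ outside $[1.2,1.8]$ and $\kappa=\frac32$ on $[1.3,1.7]$. Let $0\leq\zeta\leq1$ be a smooth function supported in $(1.1,1.9)$, equal to $1$ on $[1.2,1.8]$, with $|\zeta'|\leq20$. For $|\tau|\leq0.01$ pull $a$ back by
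$$
x\mapsto\big(\kappa(|x|)+\tau\zeta(|x|)\big)\,x/|x|.
$$
These maps have bounded derivatives and are radially homotopic to the identity. The energy of the pullback on the shell is at most $CA$ on average over $\tau$. For $1.2\leq|x|\leq1.8$ this follows by integrating in $\tau$ first, and elsewhere the maps are uniformly bi-Lipschitz. Fix $\tau$ for which the bound holds.

On $\{1.3\leq|x|\leq1.7\}$ the new connection is the radial pullback of a connection $a_0$ on $S^{m-1}$ with $\int|a_0|^m\leq CA$. Moreover, $a_0\sim0$ because $a_0$ is pulled back from a ball. Let $H$ be the homotopy from Lemma~\ref{L:sphere}(ii). Let $0\leq\chi\leq1$ be a smooth function supported in $(1.3,1.7)$ and equal to $1$ near $\frac32$. On $\{1.3\leq|x|\leq1.7\}$ replace the connection by the pullback of $H$ under $x\mapsto(x/|x|,\chi(|x|))$. The result vanishes near $|x|=\frac32$ and has energy at most $C(A)$. Replacing $\chi$ by $t\chi$ gives a homotopy to it.

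\smallskip\noindent{\bf Removing the middle.} After both shells are cut the connection restricts to a compactly supported connection $a_1$ on $W:=\{\frac32\delta<|x|<\frac34R\}$. Extend $a_1$ by zero to $S^m=\R^m\cup\{\infty\}$. By conformal invariance and Lemma~\ref{L:sphere}(i) there is a homotopy $H_1$ from $a_1$ to a charge $\omega$ with periods bounded by $C(A)$.

Choose a closed annulus in $W$ containing the support of $a_1$. Let $\Theta:S^m\to S^m$ be a smooth radial map that is the identity on this annulus and preserves the two complementary caps. We require that it send neighborhoods of the two components of $S^m\setminus W$ to $0$ and $\infty$. Then $\Theta^*a_1=a_1$. The homotopy $\Theta^*H_1$ vanishes over these neighborhoods, since forms of degree at least $2$ vanish on $\{\mathrm{pt}\}\times[0,1]$. It ends at the charge $\Theta^*\omega$, which is compactly supported in $W$ and has the same periods as $\omega$.

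Finally, replace this charge by one with the same periods whose forms are multiples of a single bump form supported in $\{R/4<|x|<R/2\}$. Its energy is at most $C(A)$.
\end{proof}

\section{Admissible forms and the bounded gauge}\label{S5}

In this section $p$ is again arbitrary. We show that integral bounds below the scale $r$ can be turned into pointwise bounds by a gauge transformation.

For $0\leq i\leq m$ let $U_i$ be the open $(\frac18-is_0)$-neighborhood of $L$ in the maximum norm.
\begin{definition}[Admissible and tame forms]
A smooth form $\omega$ of degree $j\geq1$ on $U_i$ is admissible if
$$
t^p\av_{B(y,t)}|\omega|^{p/j}\leq C\quad\text{for all }B(y,t)\subset U_i\text{ with }t\leq r(y)/4.
$$
It is tame if $|\omega|\leq Cr^{-j}$. A connection is admissible or tame if so are its values on the generators of degree at most $m$.
\end{definition}
These notions are meant quantitatively: below, the constants in conclusions depend only on the constants in hypotheses and on the fixed data. Tame forms are admissible because $r\geq3t$ on the balls in question. Both classes are closed under products. For admissible forms this follows from
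$$
|\omega_1\wedge\omega_2|^{p/(j_1+j_2)}\leq C\big(|\omega_1|^{p/j_1}+|\omega_2|^{p/j_2}\big).
$$

We now use de Rham's regularization \cite{dR} with a variable radius. Mollifying $r/40$ we get a smooth function $\varrho$ with $r/50\leq\varrho\leq r/30$ and $|\nabla\varrho|\leq1$. For $w$ in the unit ball of $\R^D$ set $\Phi_w(x,\tau):=x+\tau\varrho(x)w$, and define
$$
\mathcal R\omega:=\av_w\,(\Phi_w^*\omega)\big|_{\tau=1},\qquad
\mathcal T\omega:=-\av_w\,(I\Phi_w^*\omega)\big|_{\tau=1}.
$$
These operators take smooth forms on $U_i$ to smooth forms on $U_{i+1}$. By \eqref{Iformula},
\begin{equation}\label{RT}
\omega=\mathcal R\omega+d\mathcal T\omega+\mathcal Td\omega.
\end{equation}
Since $|\partial_x\Phi_w|\leq2$ and $|\partial_\tau\Phi_w|\leq\varrho$ we also have
\begin{equation}\label{kernel}
|\mathcal R\omega(x)|\leq C\av_{B(x,\varrho(x))}|\omega|,\qquad
|\mathcal T\omega(x)|\leq C\int_0^{\varrho(x)}\av_{B(x,s)}|\omega|\;ds.
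\end{equation}

\begin{lemma}\label{L:RT}
Let $\omega$ be a $j$-form on $U_i$ with $j\geq2$.

\noindent{\rm(i)} If $\omega$ is tame then $\mathcal T\omega$ is tame.

\noindent{\rm(ii)} If $\omega$ is admissible and $j\leq p$ then $\mathcal R\omega$ is tame.

\noindent{\rm(iii)} If $\omega$ is admissible and $j<p$ then $\mathcal T\omega$ is admissible.
\end{lemma}
\begin{proof}
(i) This follows from \eqref{kernel}, since $r\geq r(x)/2$ on $B(x,\varrho(x))$.

(ii) By Jensen's inequality
\begin{equation}\label{jensen}
\av_{B(x,s)}|\omega|\leq Cs^{-j}\quad\text{for }x\in U_{i+1},\ s\leq\varrho(x),
\end{equation}
and it suffices to take $s=\varrho(x)$.

(iii) This is a local form of Adams' inequality \cite{Ad}, which we prove by Hedberg's method \cite{He}. Let $B=B(y,t)\subset U_{i+1}$ with $t\leq r(y)/4$. Let $G$ be the Hardy--Littlewood maximal function of $|\omega|$ cut off to $B(y,2t)$. For $x\in B$ and $s\leq t$ the average in \eqref{jensen} is also bounded by $G(x)$. Hence
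$$
|\mathcal T\omega(x)|\leq C\int_0^\infty\min\big(G(x),s^{-j}\big)\,ds+C\int_t^\infty s^{-j}\,ds
\leq C\big(G(x)^{(j-1)/j}+t^{1-j}\big).
$$
Since $p/j>1$ the maximal inequality gives
$$
\av_B|\mathcal T\omega|^{p/(j-1)}\leq C\av_{B(y,2t)}|\omega|^{p/j}+Ct^{-p}.
$$
On $B(y,2t)$ we have $r\geq2t$. Cover this ball by a bounded number of balls of radius $t/2$ centered in it. They lie in $U_i$ and admissibility applies to each of them, so the right-hand side is at most $Ct^{-p}$.
\end{proof}

\begin{lemma}[Bounded gauge]\label{L:gauge}
Every admissible connection $a$ on $U_0$ is gauge equivalent over $U_m$ to a tame connection $b$. Moreover, $|b|$ vanishes near any point $x$ such that $a$ vanishes near all points that can be reached from $x$ in at most $m$ steps, a step from $y$ having length at most $\varrho(y)$.
\end{lemma}
\begin{proof}
We construct $H$ and $b$ in degree $j\leq m$ over $U_j$ by Lemma~\ref{L:extend}. The inductive claim is that the forms $b(v)$ are tame, and that for $j<m$ all coefficients of $H(v)$ are admissible.

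Let $\deg v=j\leq m$. By the inductive hypothesis and closure under products the form $b(dv)$ is tame, while $\gamma_v$ and the coefficients of $IH(dv)$ are admissible. Set $\eta_v:=-\mathcal T\gamma_v$. Since $d\gamma_v=b(dv)$ we get from \eqref{RT}
$$
b(v)=\gamma_v-d\mathcal T\gamma_v=\mathcal R\gamma_v+\mathcal T\big(b(dv)\big).
$$
This form is tame by Lemma~\ref{L:RT}(i),(ii). If $j<m$ then $j<p$ and $\eta_v$ is admissible by Lemma~\ref{L:RT}(iii). So is $d\eta_v=b(v)-\gamma_v$. By \eqref{ext} this accounts for all coefficients of $H(v)$ and completes the induction.

In degrees above $m$ no estimates are required and we take $\eta_v=0$. The last claim holds because $\mathcal T\omega(y)$ depends only on $\omega$ in $B(y,\varrho(y))$.
\end{proof}

Note that Lemma~\ref{L:RT}(iii) is never used for $j=p$, where its proof breaks down. The reason is that generators of degree $m$ do not appear in $dv$ for $\deg v\leq m$.

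\section{Gauge fixing and least energy}\label{S6}

In this section we prove our main results. The first says that the least energy of a homotopy class is determined, up to constants, by its gauge class.

\begin{theorem}\label{T:main}
Let $M$, $N$ be closed connected Riemannian manifolds with $N$ simply connected, and let $1\leq p<\infty$. There is a constant $C$ such that for every smooth map $f:M\to N$
$$
C^{-1}e^\mu_p[f]\ \leq\ e_{1,p}[f]\ \leq\ C\big(1+e^\mu_p[f]\big).
$$
\end{theorem}
\begin{proof}
The first inequality follows from $|g^*\mu|\leq C|dg|$. For the second let $a\sim f^*\mu$ and set $\mathcal E:=1+\int_M|a|^p$. Let $\psi$, $u$ and $r$ be as in Section~\ref{S3}, so that
$$
|\psi^*a|\leq Cu,\qquad\int_Uu^p\leq C\mathcal E.
$$
By the definition of $r$ the connection $\psi^*a$ is admissible.

If $p=m$ call an annulus from Lemma~\ref{L:scale}(ii) a {\it neck} when $R\geq2^{2m+5}\delta$. If $p>m$ there are no necks by definition. There are none for $m=1$ either, since then $u=0$. Each of the remaining annuli contributes at most $C$ to $\int r^{-m}$ by \eqref{neck}. Hence in all cases there are at most $C\mathcal E$ necks and
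\begin{equation}\label{thick}
\int_{L\setminus\text{necks}}r^{-p}\leq C\mathcal E.
\end{equation}

\smallskip\noindent{\bf Clearing the necks}\nopagebreak

\noindent For a neck $A\subset\sigma$ let $\widetilde A$ be the set of points of $U_\sigma$ that project orthogonally to $A$. The tangential coordinates on $A$ lie in $(\frac14,\frac34)$, so $\widetilde A$ meets no other $U_{\sigma'}$. On $U_\sigma$ the connection $\psi^*a$ is pulled back from $P_\sigma$. Apply Lemma~\ref{L:neck} to each neck and pull the homotopies back to $\widetilde A$. We obtain a connection $a'\sim\psi^*a$ on $U$. It agrees with $\psi^*a$ outside the sets $\widetilde A$, vanishes over $\{2\delta\leq|x-z|\leq R/4\}$, and satisfies $\int_A|a'|^m\leq C$.

We check that $a'$ is admissible. Let $B=B(y,t)\subset U_0$ with $t\leq r(y)/4$, and suppose that $x\in B\cap\widetilde A$. The function $r$ has the same value at $x$ and at its projection $\bar x\in A$, and this value is at least $3t$. By \eqref{neck} we get $|\bar x-z|\geq3t/2$. Since $R\geq4\delta$ the neck $A$ contains an $m$-dimensional ball of radius $t/4$ touching $\bar x$. The necks are disjoint, so $B$ meets at most $C$ of the sets $\widetilde A$. Each of them adds at most $Ct^{D-m}$ to $\int_B|a'|^m$, as required.

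\smallskip\noindent{\bf Gauge fixing}\nopagebreak

\noindent Apply Lemma~\ref{L:gauge} to $a'$ and restrict the result to $L$. We get a connection $b$ on $L$ with
$$
b\sim(f\circ\psi|_L)^*\mu,\qquad|b|\leq C/r.
$$
Over a neck $\varrho$ is at most $1/15$ of the tangential distance to $z$. Therefore $b=0$ on $\{\delta'\leq|x-z|\leq R'\}$, where
$$
\delta':=2^{m+1}\delta,\qquad R':=2^{-m-2}R\geq4\delta'.
$$

\smallskip\noindent{\bf Shortening the necks}\nopagebreak

\noindent Start with $\rho:=r|_L$ and consider one neck. Set $\beta:=2\delta'/R'$. Let $\Psi:L\to L$ be a radial diffeomorphism of the ball $\{|x-z|\leq R'\}$ that extends smoothly by the identity and satisfies
$$
\Psi(x)=z+\beta(x-z)\quad\text{for }|x-z|\leq R'/2.
$$
Replace $b$ by $\Psi^*b$, which vanishes on the shell $\{R'/2\leq|x-z|\leq R'\}$. On $\{|x-z|\leq R'/2\}$ replace $\rho$ by $\beta^{-1}\rho\circ\Psi$. This changes neither its Lipschitz constant nor the constant in $|b|\leq C/\rho$. The integral of $\rho^{-m}$ over this ball equals the old integral over $\{|x-z|\leq\delta'\}$.

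By \eqref{neck} the new $\rho$ is $1$-Lipschitz and comparable to $R'$ on both boundary spheres of the shell. Interpolate it linearly along the radii. On the shell it is then $C$-Lipschitz with $\int\rho^{-m}\leq C$.

Every other neck is either untouched or moved by a similarity along with $b$ and $\rho$. So is every shell created earlier. Hence we can treat all the necks in turn, and the constants do not accumulate. The two ends of a neck that remain have bounded ratios of radii and contribute at most $C$ to $\int\rho^{-m}$. In the end we have a map $F$ homotopic to $f\circ h|_L$, a connection $b\sim F^*\mu$ and a function $\rho$ that is $C$-Lipschitz on each cube. It is bounded by $C$ because it still equals $r$ on the boundaries of the cubes. By \eqref{thick} and the bound on the number of necks,
$$
|b|\leq C/\rho,\qquad\int_L\rho^{-p}\leq C\mathcal E.
$$
Lemma~\ref{L:shadow} now gives a Lipschitz map $g_m:L\to N$ homotopic to $f\circ h|_L$ with $\int_L|dg_m|^p\leq C\mathcal E$.

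\smallskip\noindent{\bf Extension}\nopagebreak

\noindent If $m<n$ we extend over the higher skeleta $K^{(i)}$ by White's construction \cite{Wh}. Let $m<i\leq n$, then $i>p$. Suppose that $g_{i-1}$ is Lipschitz on $K^{(i-1)}$ and homotopic to the restriction of $f\circ h$. By homotopy extension and approximation it has a Lipschitz extension $G$ to $K^{(i)}$ with the same property. Identify each $i$-cube $Q$ with $[-1,1]^i$ and set
$$
g_i(x):=G\big(x/\max(\ve,|x|_\infty)\big).
$$
This map is homotopic to $G$ relative to $K^{(i-1)}$, and
$$
\int_Q|dg_i|^p\leq C\int_0^1s^{i-1-p}\,ds\int_{\partial Q}|dg_{i-1}|^p+C\ve^{i-p}\Lip(G)^p.
$$
For small $\ve$ the last term is at most $1$, so the energy of $g_i$ is again at most $C\mathcal E$. The Lipschitz map $g:=g_n\circ h^{-1}$ is homotopic to $f$ and $E_{1,p}(g)\leq C\mathcal E$. It remains to take the infimum over $a$.
\end{proof}

We can now answer the question from the Introduction.

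\begin{theorem}\label{T:minors}
Let $N$ be a closed simply connected Riemannian manifold and $k\geq2$. The following are equivalent.

\noindent{\rm(i)} The groups $\pi_j(N)$ are finite for all $j<k$.

\noindent{\rm(ii)} For every closed connected Riemannian manifold $M$ and every $1\leq p<\infty$ there is a constant $C$ such that for all smooth maps $f:M\to N$
$$
e_{k,p}[f]\ \leq\ e_{1,p}[f]\ \leq\ C\big(1+e_{k,p}[f]\big).
$$
In particular, {\rm(ii)} holds with $k=2$ for every $N$.
\end{theorem}
\begin{proof}
If (i) fails then so does (ii) by Example~\ref{E:fail}. If (i) holds then by \eqref{Vj} every generator $v$ has degree $j\geq k$. For any $g$ homotopic to $f$ we get from \eqref{mono}
$$
|g^*\mu(v)|^{1/j}\leq C|{\wedge^j}dg|^{1/j}\leq C|{\wedge^k}dg|^{1/k}.
$$
Hence $e^\mu_p[f]\leq Ce_{k,p}[f]$, and Theorem~\ref{T:main} applies.
\end{proof}

\begin{remark*}
In general the additive constants can not be dropped. There are homotopically nontrivial maps $S^4\to S^3$ with arbitrarily small $3\times3$ minors \cite{Gu}. For their class $e_{3,p}=e^\mu_p=0$, while $e_{1,p}>0$ for $p\geq4$.
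\end{remark*}

Theorem~\ref{T:minors} transfers any growth law for the least $p$-energy to the area energy and back, including any logarithmic corrections. For special targets even fewer minors suffice. The next statement with $p=4$ concerns the strong coupling limit of the Faddeev model studied in \cite{SS}.

\begin{corollary}
Let $\omega$ be the K\"ahler form of $\C{\bf P}^l$ and $1\leq p<\infty$. For all smooth maps $f:M\to\C{\bf P}^l$
$$
e_{1,p}[f]\leq C\Big(1+\int_M|f^*\omega|^{p/2}\Big).
$$
\end{corollary}
\begin{proof}
The minimal model has generators $v$, $w$ with $dv=0$, $dw=v^{l+1}$. One can take $\mu(v)=\omega$ and $\mu(w)=0$, so $|f^*\mu|\leq|f^*\omega|^{1/2}$.
\end{proof}

Finally, the least energy is a coarse invariant of rational homotopy type.

\begin{corollary}
Let $\varphi:N\to N'$ be a smooth map of closed simply connected manifolds inducing an isomorphism in real cohomology, and let $1\leq p<\infty$. For all smooth maps $f:M\to N$
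$$
C^{-1}e_{1,p}[\varphi\circ f]\leq e_{1,p}[f]\leq C\big(1+e_{1,p}[\varphi\circ f]\big).
$$
\end{corollary}
\begin{proof}
The first inequality is the chain rule. If $\mu'$ is a minimal model of $N'$ then $\mu:=\varphi^*\mu'$ is a minimal model of $N$ and $f^*\mu=(\varphi\circ f)^*\mu'$. Thus $e^\mu_p[f]=e^{\mu'}_p[\varphi\circ f]$, and we apply Theorem~\ref{T:main} to both targets.
\end{proof}

\section*{Open problems}

We have assumed throughout that the target is simply connected. It is natural to expect that Theorem~\ref{T:minors} remains true when $\pi_1(N)$ is finite. Our gauge transformations are local, and the main missing ingredient appears to be an equivariant version of the shadowing principle.

Theorem~\ref{T:main} reduces the growth of least energies to a minimization problem for differential forms, but does not solve that problem. One would like to read the growth directly from the minimal models of $M$ and $N$.

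Finally, our constants are far from optimal. For the classes of maps $S^3\to S^2$ with large Hopf invariant we do not know whether the ratio $e_{1,3}/e_{2,3}$ tends to $1$. This would say that nearly minimizing maps can be chosen nearly conformal in the directions transverse to their fibers.

\end{document}
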